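\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Bil}{Bil}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Es}{\mathscr E}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Oc}{\mathcal O}
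\newcommand{\Pc}{\mathcal P}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Gsf}{\mathsf G}
\newcommand{\Psf}{\mathsf P}
\newcommand{\bd}{\partial_\infty\Gamma}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\title{Optimal regularity of horospherical foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the H\"older exponent of the horospherical foliations of every closed, strictly $1/4$-pinched, negatively curved manifold of dimension at least three. Unless the curvature is constant, it equals the bunching constant given by the eigenvalues of the closed geodesics. In odd dimensions we determine exactly when these foliations are $C^\alpha$ for some $\alpha>1$. With no pinching assumption, we show that they are $C^\alpha$ for all $\alpha<2$ only when the manifold is locally symmetric.
\end{abstract}

\maketitle
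\tableofcontents

\section{Introduction}

Let $N$ be a closed connected $C^\infty$ Riemannian manifold with negative sectional curvature and dimension $n+1\ge3$, let $\wt N$ be its universal cover, and let $\Gamma=\pi_1(N)$. Each point $x$ of the Gromov boundary $\bd$ determines a Busemann function $b_x$ on $\wt N$, up to an additive constant. For $o\in\wt N$, we call
\[
\Lambda_o=\{(d_ob_x,\Hess_ob_x):x\in\bd\}\subset T_o^*\wt N\oplus\Sym_2(T_o^*\wt N)
\]
the \emph{limit set of $N$ at $o$}. It is the graph of a continuous map on the unit sphere, and in constant curvature it is a Veronese sphere. The stable bundle $E^s$ of the geodesic flow, which is the tangent bundle of the stable horospherical foliation, is described by the same Hessians. So $\Lambda_o$ records the restriction of $E^s$ to the sphere $T^1_o\wt N$. Set
\[
\alpha(N)=\sup\{\alpha>0: E^s\text{ is }C^\alpha\},
\]
where $C^{k+\beta}$ means $C^{k,\beta}$ for $k$ an integer and $0<\beta<1$.

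For limit sets of linear groups, exponents of this kind can be read from eigenvalues. Guichard \cite{Gui} did this for divisible strictly convex domains. Zhang and Zimmer \cite[Theorem 6.1]{ZZ} treated irreducible hyperconvex Anosov representations whose limit set is a manifold. Under a spanning hypothesis, they showed that the optimal exponent is the infimum over the group of the following ratio: the weakest rate of contraction normal to the limit set, divided by the strongest rate tangent to it.

This paper concerns the same problem for $\Lambda_o$, where there is no ambient Lie group. For a periodic point $p$ of the geodesic flow, let $\lambda_1(p)\ge\dots\ge\lambda_n(p)>1$ be the moduli of the unstable eigenvalues of its return map. The tangential rates are now $\log\lambda_i$ and the normal rates are $\log\lambda_i\lambda_j$, so we define
\[
\kappa(p)=\frac{\log\lambda_n(p)}{\log\lambda_1(p)}\qquad\text{and}\qquad \Es(N)=\inf_p\,2\kappa(p)\in(0,2].
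\]
If the curvature lies in $[-b^2,-a^2]$, then $\Es(N)\ge2a/b$. In particular, $\Es(N)>1$ when $N$ is strictly $1/4$-pinched.

Extending work of Hirsch and Pugh \cite{HP}, Hasselblatt \cite{Has94a,Has94b} proved that $\alpha(N)\ge\Es(N)$. He also showed, by perturbing the metric, that bunching estimates are sharp for generic metrics. Such arguments do not apply to a given metric, and the inequality can be strict: a complex hyperbolic manifold has $\Es(N)=1$ and $\alpha(N)=\infty$. Our main result says that when $\Es(N)>1$, the only exceptions have constant curvature.

\begin{theorem}[see Theorem \ref{thm:bunched}]\label{thm:main}
Suppose $\Es(N)>1$ and the curvature of $N$ is not constant. Then
\[
\alpha(N)=\Es(N).
\]
Moreover, for every $o\in\wt N$ and every non-empty open set $U\subset\Lambda_o$,
\[
\Es(N)=\sup\{\alpha>1: U\text{ is a }C^\alpha\text{-submanifold}\}.
\]
\end{theorem}

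There is no genericity, irreducibility or spanning hypothesis here. In odd dimensions, the condition $\Es(N)>1$ is also necessary for regularity above $C^1$.

\begin{theorem}[see Theorem \ref{thm:nec}]\label{thm:odd}
If $\dim N$ is odd, then the following are equivalent:
\begin{enumerate}
\item[($\dagger$)] $\Es(N)>1$,
\item[($\ddagger$)] $E^s$ is $C^\alpha$ for some $\alpha>1$.
\end{enumerate}
\end{theorem}

Complex hyperbolic manifolds show that the parity assumption cannot be dropped. Since ($\dagger$) is an open condition (Remark \ref{rem:open}), we obtain the following.

\begin{corollary}
On a closed odd-dimensional manifold, the negatively curved metrics that satisfy $(\ddagger)$ form an open set in the $C^\infty$ topology.
\end{corollary}

Our last result needs no assumption on pinching or parity.

\begin{theorem}[see Theorem \ref{thm:nec}]\label{thm:gap}
Suppose $N$ is not locally symmetric. Then $\alpha(N)<2$. More precisely, there are periodic points $p$ with $\kappa(p)<1$, and each of them satisfies
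\[
\alpha(N)\le\max\{1+\kappa(p),\,2-\kappa(p)\}.
\]
\end{theorem}

Earlier rigidity theorems start from more regularity. For surfaces, Ghys \cite{Ghy} and Hurder and Katok \cite{HK} proved that a $C^2$ splitting forces constant curvature. The splitting of a surface is always $C^\alpha$ for all $\alpha<2$, so Theorem \ref{thm:gap} requires $\dim N\ge3$. In higher dimensions, work of Kanai \cite{Kan} and of Feres and Katok \cite{FK} led to the following theorem, which we will use.

\begin{theorem}[Benoist--Foulon--Labourie \cite{BFL}, Besson--Courtois--Gallot \cite{BCG}]\label{thm:BFL}
If $E^s$ is $C^\infty$, then $N$ is locally symmetric.
\end{theorem}

Hasselblatt \cite{Has92} replaced $C^\infty$ by a finite degree of smoothness, which is at least two and depends on the rates of the flow. Hamenst\"adt \cite{Ham} showed that a $C^2$ splitting makes the Liouville measure a measure of maximal entropy. Hence rigidity at $C^2$ follows from the recently announced proof of Katok's entropy conjecture \cite{OAI}. We do not use these results, and all our rigidity thresholds lie strictly below $2$.

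\begin{remark}\
\begin{enumerate}
\item We do not compute $\alpha(N)$ when $\Es(N)\le1$. If such an $N$ is not locally symmetric, our results give $\alpha(N)\le1$ in odd dimensions and $\alpha(N)\le2-\Es(N)/2$ in even dimensions.
\item The theorems in the body of the paper apply to every smooth contact Anosov flow that is orbit equivalent to the geodesic flow of $N$. Their conclusion is that $E^s$ is $C^\infty$.
\end{enumerate}
\end{remark}

The proofs go as follows. If $E^s$ is more regular than a periodic point $p$ predicts, then one component of $E^s$ is smooth along the fastest directions in the unstable leaf of $p$. In Section \ref{sec:suff} we use Fourier analysis to spread this partial smoothness along the stable leaves. The outcome is that $E^s$ is $C^\infty$, unless some stable leaf carries a polynomial obstruction which we call a degenerate pair. The absence of such pairs plays the role of the spanning hypothesis in \cite{ZZ}. In Sections \ref{sec:optimal} and \ref{sec:nec} we deal with this obstruction, using the action of $\Gamma$ on the sphere $\bd$.

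\section{Contact Anosov flows}\label{sec:prelim}

\subsection{Notation}
Throughout, $\varphi_t$ is the Reeb flow of a smooth contact form $\eta$ on a closed manifold $X$ of dimension $2n+1\ge5$. We assume that $\varphi_t$ is Anosov and orbit equivalent to the geodesic flow of $N$. The numbers $\kappa(p)$ and $\Es$ are defined as above. They do not change when we pass to a finite cover.

The bundles $E^s$ and $E^u$ are Lagrangian for $\omega=d\eta$ in $\Cc=\ker\eta=E^s\oplus E^u$. We use the identifications
\[
E^u=\Cc/E^s=(E^s)^*,\qquad E^s=\Cc/E^u=(E^u)^*,\qquad \Hom(E^s,E^u)=\Bil,
\]
where $\Bil$ is the bundle of bilinear forms on $E^s$, and a map $Q$ corresponds to the form $\omega(Q\,\cdot,\cdot)$. A \emph{tensor bundle} is a tensor product of copies of $E^s$ and its dual.

A family of maps is \emph{uniformly smooth} if its derivatives of each order are bounded over the family. The strong leaves $W^s(v)$ and $W^u(v)$ are uniformly smooth \cite{HPS}. We write $W^s_R(v)$ for the closed ball of radius $R$ in $W^s(v)$. The letter $C$ denotes a constant that may change from line to line. Fix $c,L>0$ such that, for $t\ge0$,
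\begin{equation}\label{eq:rates}
\norm{D\varphi_t|E^s},\ \norm{D\varphi_{-t}|E^u}\le Ce^{-ct}\qquad\text{and}\qquad\norm{D\varphi_{\pm t}}\le Ce^{Lt/4}.
\end{equation}

Let $\wt X$ be the cover of $X$ corresponding to $T^1\wt N$. Each $v\in\wt X$ has endpoints $v^\pm\in\bd$. The map $w\mapsto w^+$ is constant on weak stable leaves and restricts to a homeomorphism $W^u(v)\to\bd-\{v^-\}$. The symmetric statement holds for $w\mapsto w^-$. The space $\bd$ is an $n$-sphere, $\Gamma$ acts minimally on it, and every $\gamma\ne1$ acts with north-south dynamics. In particular, weak leaves are dense in $X$, and we have the following.

\begin{observation}\label{obs:min}
A semicontinuous $\Gamma$-invariant function on $\bd$ that takes finitely many values is constant.
\end{observation}

For the geodesic flow, the flip $v\mapsto-v$ exchanges $E^s$ and $E^u$, so these bundles have the same regularity.

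\subsection{Eigenvalues and bunching}
Let $A_t(v)=D\varphi_t|E^u(v)$. We need the known lower bound \cite{Has94a,Has94b} in the following form.

\begin{theorem}\label{thm:lower}
If $0<r<\Es$, then $\norm{A_t(v)}^r\norm{A_t(v)^{-1}}^2$ tends to zero exponentially as $t\to+\infty$, uniformly in $v$. Moreover, $E^s$ and $E^u$ are $C^r$.
\end{theorem}

\begin{proof}
The logarithm of this product is a subadditive cocycle. For an ergodic measure with extreme unstable Lyapunov exponents $\mu_1\ge\mu_n$, its growth rate is $r\mu_1-2\mu_n$. Lyapunov exponents of ergodic measures are limits of those of periodic orbits, by \cite[Theorem 1.4]{Kal} applied to a Markov coding. So $2\mu_n\ge\Es\mu_1$, and the growth rate is at most $(r-\Es)c$. The uniform growth rate of a continuous subadditive cocycle is the supremum of its rates for ergodic measures \cite{Sch}, which gives the first claim. By duality, $\norm{D\varphi_t|E^s(v)}$ is comparable to $\norm{A_t(v)^{-1}}$. So the first claim is the bunching condition under which both bundles are $C^r$ \cite{HPS,Has94a}.
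\end{proof}

\begin{remark}\label{rem:open}
It follows that $\Es>1$ if and only if there is $t>0$ with $\norm{A_t(v)}\norm{A_t(v)^{-1}}^2<1$ for all $v$. This is an open condition on the flow.
\end{remark}

\begin{theorem}[{Butler \cite[Theorem 1.1]{But}}]\label{thm:butler}
If $\kappa(p)=1$ for every periodic point of the geodesic flow of $N$, then $N$ has constant curvature.
\end{theorem}

\subsection{Foliation charts}
\textbf{From now on we assume that $E^s$ and $E^u$ are $C^{r_0}$ for some $r_0\in(1,2)$.}

A \emph{box} is a small smooth transversal to the flow, with smooth coordinates in $\Rb^n\times\Rb^n$, in which the stable plaques are the graphs of maps $a\mapsto h(a,y)$. Here $a$ and $y$ range over balls centered at $0$, and $h(0,y)=y$. Projecting along the flow, we identify $\Cc$ with the tangent bundle of the box and local strong leaves with plaques. Finitely many boxes suffice, and we shrink them slightly without comment.

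Fix an even Schwartz function $\psi$ on $\Rb^n$ that generates a Littlewood--Paley decomposition, so that $\widehat\psi$ is supported in an annulus. Let $\psi_\tau(y)=\tau^{-n}\psi(y/\tau)$. Recall that for non-integer $r>0$, a bounded continuous function $f$ is locally $C^r$ on an open set if and only if $\psi_\tau*f=O(\tau^r)$ locally uniformly there. To apply this to $h(a,\cdot)$, we cut it off near the edge of its domain.

\begin{lemma}\label{lem:chart}
Let $1<r'<r$ be non-integers.
\begin{enumerate}
\item If $E^s$ is $C^r$, then $(a,y)\mapsto(a,h(a,y))$ is a $C^r$ diffeomorphism onto its image.
\item If $\psi_\tau*h(a,\cdot)=O(\tau^r)$ uniformly, then every $\partial_a^kh$ is $C^{r'}$, and $E^s$ is $C^{r'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the dependence of solutions of differential equations on their initial conditions. For (2), let $h_\tau=\psi_\tau*h$, with convolution in $y$. For every $m$, the derivatives $\partial_a^mh_\tau$ are bounded independently of $\tau$. Interpolating with $h_\tau=O(\tau^r)$ and then using Bernstein's inequality gives $\partial_a^k\partial_y^lh_\tau=O(\tau^{r'-|l|})$ for all $k,l$. Summing over dyadic $\tau$ shows that $\partial_a^kh$ is $C^{r'}$. The slope of the plaque at $(a,h(a,y))$ is $\partial_ah(a,y)$, so $E^s$ is $C^{r'}$.
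\end{proof}

Next we straighten the foliation near one plaque as far as its regularity allows. Suppose $r>1$ is not an integer and $E^s$ is $C^{r'}$ for some $r'>r$. Put
\[
\sigma=\min\{1,r-1\}.
\]
Given $y_0$, let $T(a,z)$ be the Taylor polynomial of degree $\lfloor r\rfloor$ of $z\mapsto h(a,y_0+z)$. By Lemma \ref{lem:chart}, the map $(a,z)\mapsto(a,T(a,z))$ defines coordinates on a neighborhood of uniform size of the plaque $y_0$. These coordinates are uniformly smooth as $y_0$ varies. We call them \emph{adapted coordinates}. In them the plaques are the graphs $z=y+\rho(a,y)$, where
\begin{equation}\label{eq:rho}
h(a,y_0+y)=T\big(a,y+\rho(a,y)\big)\qquad\text{and}\qquad\rho(0,y)=0.
\end{equation}
Let $S(a,z):\Rb^n\to\Rb^n$ be the linear map whose graph is $E^s(a,z)$.

\begin{lemma}\label{lem:adapted}
Uniformly in $y_0$, we have $\partial_a^k\rho(a,y)=O(|y|^r)$ for each $k$. If $|a'-a|=O(|z|)$, then
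\[
S(a',z)=\partial_a\rho(a,z)+O(|z|^{r+\sigma}).
\]
\end{lemma}

\begin{proof}
Each $\partial_a^k\rho$ is bounded in $C^r$, and its Taylor polynomial in $y$ at $0$ vanishes. This gives the first claim, and also $\partial_y\partial_a\rho=O(|y|^{r-1})$. Write $z=y+\rho(a',y)$. Then $|z-y|=O(|z|^r)$ and $S(a',z)=\partial_a\rho(a',y)$. Replacing $y$ by $z$ costs $O(|z|^{2r-1})$, and replacing $a'$ by $a$ costs $O(|z|^{r+1})$.
\end{proof}

\subsection{Parallel transport}
The following structures are the restrictions of Kanai's connection \cite{Kan} to the leaves. The derivative of the stable holonomy identifies the fibers of $E^u=\Cc/E^s$ along a stable leaf. By duality it identifies the fibers of every tensor bundle. We call this \emph{$s$-parallel transport}. In a box it is given by $\partial_yh$, so it is continuous, and it is uniformly smooth along stable leaves by Lemma \ref{lem:chart}. It commutes with the flow.

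The plaques are Lagrangian. Differentiating this condition in $y_i$ shows that the $1$-forms $\omega((0,\partial_{y_i}h),\cdot)$ are closed on each plaque. Thus the $s$-parallel $1$-forms on $W^s(v)$ are closed, and integrating them gives a map $W^s(v)\to E^s(v)$. These maps are diffeomorphisms on balls of uniform size, and they conjugate $\varphi_t$ to $D\varphi_t$. Since the flow contracts the leaves, they are global diffeomorphisms. We call them \emph{affine coordinates}. In these coordinates the $s$-parallel tensors are the constant ones. It therefore makes sense to speak of \emph{polynomial sections} of a tensor bundle along a stable leaf, and the flow preserves their degree.

We define $u$-parallel transport and affine coordinates on unstable leaves in the same way. The point of $W^u(v)$ with coordinate $e\in E^u(v)$ is written $v+e$.

Let $\partial^+$ denote $\bd$ with the $C^{r_0}$ structure whose charts are the unstable leaves, and define $\partial^-$ using the stable leaves. Then $\Gamma$ acts by diffeomorphisms on both, and
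\[
E^u(v)=T_{v^+}\partial^+,\qquad E^s(v)=T_{v^-}\partial^-.
\]

\begin{definition}
A subbundle of a tensor bundle over $X$, or a reduction of the frame bundle of $E^s$, is \emph{$u$-parallel} if it is continuous and invariant under the flow and $u$-parallel transport. We define \emph{$s$-parallel} in the same way, and \emph{parallel} means both.
\end{definition}

The $u$-parallel objects are exactly those that come from continuous $\Gamma$-invariant objects on $\partial^-$.

\section{Invariant structures on the boundary}\label{sec:boundary}

Call a distribution on $\partial^\pm$ \emph{integrable} if it is locally the kernel of the differential of a $C^1$ submersion. The next lemma is due to Foulon \cite{Fou}. We include a proof.

\begin{lemma}\label{lem:foliation}
A $\Gamma$-invariant integrable distribution on $\partial^\pm$ has rank $0$ or $n$.
\end{lemma}

\begin{proof}
Suppose not, and fix $\gamma\ne1$ with attracting and repelling points $\gamma^+$ and $\gamma^-$. Call a path \emph{admissible} if it is tangent to the distribution and avoids $\gamma^-$. Since the rank is positive, a product chart at $\gamma^-$ shows that every point other than $\gamma^-$ is joined by an admissible path to a fixed compact set $K\subset\bd-\{\gamma^-\}$.

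Choose nested product neighborhoods $U_1\subset U_0$ of $\gamma^+$ with $\gamma^-\notin U_0$ and $\gamma^{-1}U_1\subset U_0$. Let $\pi$ be the defining submersion on $U_0$, and let $U\subset U_1$ be an open neighborhood of $\gamma^+$ with $\gamma U\subset U$. If $z,z'\in U$ and $\pi(\gamma z)=\pi(\gamma z')$, then $\gamma z$ and $\gamma z'$ are joined by an admissible path in $U_1$, and so $\pi(z)=\pi(z')$.

Let $z\in U$, and let $m$ be so large that $\gamma^mK\subset U$. Joining $\gamma^{-m}z$ to $K$ and applying $\gamma^m$ gives an admissible path from $z$ to some $z_m\in\gamma^mK$. A power $\gamma^j$ moves this path into $U$. Hence $\pi(\gamma^jz)=\pi(\gamma^jz_m)$, and so $\pi(z)=\pi(z_m)$. Letting $m\to\infty$ gives $\pi(z)=\pi(\gamma^+)$. Thus $\pi$ is constant on $U$, which is a contradiction.
\end{proof}

We also need a version of the algebraic hull of a cocycle \cite{Zim}.

\begin{lemma}\label{lem:hull}
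After replacing $\Gamma$ by a subgroup of finite index, there are a closed connected subgroup $\Gsf\le\GL_n(\Rb)$ and a $u$-parallel $\Gsf$-reduction $\Psf$ of the frame bundle of $E^s$ with the following property: every $u$-parallel subbundle of a tensor bundle is represented by one fixed subspace in all frames of $\Psf$. The same statement holds with ``parallel'' in place of ``$u$-parallel'' throughout.
\end{lemma}

We call $(\Psf,\Gsf)$ a \emph{$u$-parallel hull} or a \emph{parallel hull}, respectively.

\begin{proof}
The two cases have the same proof, and we work on $\partial^-$. Consider reductions of the given kind that are invariant under some subgroup of finite index, and whose group is the identity component of a real algebraic group. A component of the full frame bundle is an example. Choose $(\Psf,\Gsf)$ with $\dim\Gsf$ minimal, and replace $\Gamma$ by the corresponding subgroup.

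A subbundle of the given kind defines a continuous, $\Gamma$-invariant, $\Gsf$-equivariant map $f$ from $\Psf$ to a Grassmannian. Let $\Oc$ be an orbit in its image. The points of $\partial^-$ whose fiber maps into $\overline\Oc$ form a non-empty closed invariant set, so $f(\Psf)\subset\overline\Oc$. Thus all orbits in the image have the same closure. Orbits of $\Gsf$ are locally closed, so $f(\Psf)=\Oc$.

A fiber of $f$ is therefore a reduction to the stabilizer $\mathsf S\le\Gsf$ of a point of $\Oc$. The group $\mathsf S$ is open in a real algebraic group, so it has finitely many components. Since $\partial^-$ is simply connected, a component of this fiber is a reduction to the identity component of $\mathsf S$. It is of the given kind and is invariant under a subgroup of finite index. By minimality, $\mathsf S=\Gsf$, so $f$ is constant.
\end{proof}

\section{Sufficient conditions for smoothness}\label{sec:suff}

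Fix a periodic point $p$, and let $W\subset X$ be its weak unstable leaf, with the leaf topology. Let $V(p)\subset E^u(p)$ and $H(p)\subset E^s(p)$ be the sums of the generalized eigenspaces of the return map with moduli $\lambda_1(p)$ and $\lambda_n(p)^{-1}$, respectively. These are the fastest unstable and the slowest stable directions. Using the flow and $u$-parallel transport, extend them to bundles $V$ and $H$ over $W$. Define subbundles of $\Bil|_W$, and corresponding exponents, by
\begin{align*}
\Bc_1&=\{Q\text{ symmetric}:Q(H,H)=0\},&\alpha_1&=2\kappa(p),\\
\Bc_2&=\{Q\text{ symmetric}:Q(H,E^s)=0\},&\alpha_2&=1+\kappa(p).
\end{align*}
If $g$ is a section of $E^u$ along a stable leaf, its derivative in affine coordinates is a section $dg$ of $\Bil$.

\begin{definition}
A \emph{degenerate pair} for $\Bc_i$ consists of a non-zero constant section $\xi$ of $(E^u)^*$ and a non-constant polynomial section $g$ of $E^u$, along the same leaf $W^s(v)$, such that
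\[
\xi|_{V(w)}=0\quad\text{or}\quad dg_w\in\Bc_i(w)\qquad\text{for each }w\in W^s(v)\cap W.
\]
\end{definition}

We will use the following regularity hypothesis. It always holds for $\alpha=r_0$.
\begin{enumerate}
\item[$(R_\alpha)$] We have $1<\alpha<\min\{2,2r_0-1\}$, and $E^s$ restricts to a $C^\alpha$ bundle on some smooth $n$-disc $\Delta\subset X$ transverse to the weak stable foliation.
\end{enumerate}

\begin{theorem}\label{thm:suff}
Let $i\in\{1,2\}$. If $(R_\alpha)$ holds for some $\alpha>\alpha_i$ and there is no degenerate pair for $\Bc_i$, then $E^s$ is $C^\infty$.
\end{theorem}

In the rest of this section we write $\Bc=\Bc_i$, and $\Pi:\Bil\to\Bil/\Bc$ is the quotient map over $W$. Sections \ref{sec:fast}--\ref{sec:proofsuff} assume the hypotheses of the theorem.

\subsection{Smoothness in the fast directions}\label{sec:fast}
The complements of $E^u$ in $\Cc$ form an affine bundle modelled on $\Hom(\Cc/E^u,E^u)=\Bil$, and two Lagrangian complements differ by a symmetric form. Choose a smooth Lagrangian subbundle $\Hc\subset\Cc$ that is $C^0$-close to $E^s$, and put
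\[
F=E^s-\Hc,\qquad q=\frac{d}{ds}\Big|_{s=0}\big((\varphi_s)_*\Hc-\Hc\big).
\]
Along an unstable leaf we trivialize all tensor bundles by $u$-parallel transport. Then $F$ is symmetric and bounded in $C^1$ on unstable plaques, while $q$ is uniformly smooth on them. The invariance of $E^s$ gives
\begin{equation}\label{eq:F}
F=(\varphi_t)_*F+\int_0^t(\varphi_s)_*q\,ds.
\end{equation}
The next argument is a bootstrap in the spirit of \cite{Has92}, carried out for one component and one direction.

\begin{proposition}\label{prop:fast}
For every compact set $W_0\subset W$ and every $m\ge0$ there is $C>0$ with the following property. If $t\ge0$, $w\in\varphi_t(W_0)$, and $e\in V(w)$ is a unit vector, then $x\mapsto\Pi F(w+xe)$ is smooth on $(-1,1)$, and its $m$-th derivative is bounded by $Ce^{Lt}$.
\end{proposition}

\begin{proof}
We first claim that, after shrinking $\Delta$,
\begin{equation}\label{eq:pointwise}
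F(v+u)=(\text{an affine function of }u)+O(|u|^\alpha)
\end{equation}
uniformly for $v\in\Delta$ and small $u\in E^u(v)$. Choose $r<r_0$ with $\alpha<2r-1=r+\sigma$, and use adapted coordinates in which $v=(a,0)$. Both $\Delta$ and the unstable plaque of $v$ are uniformly smooth graphs over $z$. By Lemma \ref{lem:adapted}, the restrictions of $S$ to these two graphs differ by $O(|z|^\alpha)$. The first restriction is $C^\alpha$, so the second is affine in $z$ up to $O(|z|^\alpha)$. On the unstable plaque, $F$ is a uniformly smooth function of $(z,S)$, and $z$ is a uniformly smooth function of $u$. This proves \eqref{eq:pointwise}.

Since $F$ is symmetric, it suffices to estimate $f(x)=F(w+xe)(\ell,\ell')$ for unit vectors $\ell\in H(w)$ and $\ell'\in E^s(w)$, with $\ell'\in H(w)$ when $i=1$. We may assume $m\ge2$. Write $e_s,\ell_s,\ell'_s$ for the images of these vectors under $D\varphi_{-s}$. For $s\ge t$, the point $\varphi_{-s}w$ is at bounded unstable distance from the orbit of $p$. Transport the three vectors to that orbit. Since $\alpha>\alpha_i$, we find $\delta>0$ such that
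\[
|e_s|^\alpha|\ell_s||\ell_s'|\le Ce^{Lt}e^{-\delta(s-t)}\qquad\text{for }s\ge t.
\]
For $0\le s\le t$ the left side is at most $Ce^{Ls}$. As $|e_s|$ is bounded and $m>\alpha$,
\begin{equation}\label{eq:integral}
\int_0^\infty|e_s|^m|\ell_s||\ell'_s|\,ds\le Ce^{Lt}.
\end{equation}

The weak stable leaf of $p$ meets the interior of $\Delta$ transversely, and the backward orbit of $w$ converges to the orbit of $p$. So there are $R>0$, independent of $w$, times $t_j\to\infty$, and points $v_j\in\Delta\cap W^s_R(\varphi_{-t_j}w)$. Let $w_j=\varphi_{t_j}v_j$, so that $w_j\to w$. Move $e,\ell,\ell'$ to $w_j$ by $s$-parallel transport. For $0\le s\le t_j$ this changes $|e_s|,|\ell_s|,|\ell'_s|$ by bounded factors. The functions $f_j(x)=F(w_j+xe)(\ell,\ell')$ converge uniformly to $f$, and by \eqref{eq:F},
\[
f_j(x)=F(v_j+xe_{t_j})(\ell_{t_j},\ell'_{t_j})+\int_0^{t_j}q(\varphi_{-s}w_j+xe_s)(\ell_s,\ell'_s)\,ds.
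\]
By \eqref{eq:pointwise}, the first term is affine in $x$ up to an error that tends to zero. By \eqref{eq:integral}, the $m$-th derivative of the second term is bounded by $Ce^{Lt}$. So the $m$-th distributional derivative of $f$ satisfies the same bound, for every $m\ge2$.
\end{proof}

\subsection{A quantitative form of non-degeneracy}
In the next lemma it is essential that $c$ and $L$ do not depend on the degree $k$.

\begin{lemma}\label{lem:quant}
For every $k\ge1$ there are a compact set $W_0\subset W$ and $C>0$ with the following property. Let $v\in X$ and $t\ge0$. Along $W^s(v)$, let $\xi$ be a constant section of $(E^u)^*$ and let $g$ be a polynomial section of $E^u$ of degree at most $k$. Then there is $w\in\varphi_t(W_0)\cap W^s_{Ce^{-ct}}(v)$ such that
\[
\norm{\xi_v}\le Ce^{Lt}\norm{\xi|_{V(w)}}\qquad\text{and}\qquad\norm{dg_v}\le Ce^{Lt}\norm{\Pi\,dg_w}.
\]
\end{lemma}

\begin{proof}
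First let $t=0$. We may assume that $\norm{\xi_v}=1$, that $g(v)=0$, and that the coefficient vector of $g$ has norm one. Such triples $(v,\xi,g)$ form a compact space. For each of them there is $w\in W^s(v)\cap W$ with $\xi|_{V(w)}\ne0$ and $\Pi\,dg_w\ne0$. The intersection at $w$ is transverse, so it persists for nearby triples, and both norms stay bounded below. A finite subcover gives $W_0$ and $C$. For general $t$, pull $\xi$ and $g$ back to $W^s(\varphi_{-t}v)$, apply the case $t=0$, and use \eqref{eq:rates}.
\end{proof}

\subsection{The proof of Theorem \ref{thm:suff}}\label{sec:proofsuff}
Suppose that $r_*=\sup\{r:E^s\text{ is }C^r\}$ is finite. Choose $r\in(1,r_*)$ such that $r+\sigma/2>r_*$, where $\sigma=\min\{1,r-1\}$, and such that neither $r$ nor $r+\sigma/2$ is an integer. We will show that in every box
\begin{equation}\label{eq:goal}
\psi_\tau*h(a,\cdot)(y_0)=O(\tau^{r+\sigma/2})
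\end{equation}
uniformly in $a$ and $y_0$. By Lemma \ref{lem:chart}, this contradicts the definition of $r_*$.

Let $\theta=\sigma/(2n+2r+4)$. For small $\tau>0$, define $\epsilon$ and $t$ by
\[
\epsilon=\tau^{1-\theta},\qquad e^{Lt}=\tau^{-\theta/2}.
\]
Fix $k$ with $ck\theta\ge2L(r+1)$, so that $e^{-ckt}\le\epsilon^{r+\sigma}$. Let $W_0$ be given by Lemma \ref{lem:quant}.

Use adapted coordinates at the plaque $y_0$. Let $\chi$ be a smooth function supported in the unit ball and equal to $1$ near $0$. For $\xi\in(\Rb^n)^*$ with $\tau\xi\in\operatorname{supp}\widehat\psi$, put
\[
g_\xi(a)=\epsilon^{-n}\int e^{i\xi\cdot z}\chi(z/\epsilon)\rho(a,z)\,dz.
\]
The maps $g_\xi$ are uniformly smooth, and $g_\xi(0)=0$. Since $\partial_y\rho(a,0)=0$, the coordinate $z$ gives an $s$-parallel trivialization of $\Cc/E^s=E^u$ along the plaque $z=0$. So $\xi$ is a constant section of $(E^u)^*$ there, and the real and imaginary parts of $g_\xi$ are sections of $E^u$. The constants below do not depend on $\tau$, $\xi$ or $y_0$.

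\medskip
\noindent\textbf{Step 1:} \emph{If $w=(a,0)$ lies in $\varphi_t(W_0)$ and $|\xi|\le Ce^{Lt}\norm{\xi|_{V(w)}}$, then $\Pi\,d(g_\xi)_w=O(\epsilon^{r+\sigma})$.}

Parametrize the unstable plaque of $w$ by $z$. Let $\Theta(z,S)\in\Bil(w)$ be the difference between the graph of $S$ and $\Hc$ at the point $z$ of this plaque, moved to $w$ by $u$-parallel transport. The maps $\Theta$ are uniformly smooth near $(0,0)$. Since $E^s(w)$ is the graph of $0$, the derivative $\partial_S\Theta(0,0)$ is our identification of $\Hom(E^s,\Cc/E^s)$ with $\Bil$ at $w$. As $S=O(|z|^r)$, Lemma \ref{lem:adapted} gives
\[
F(z)=\Theta(z,0)+\partial_a\rho(a,z)+O(|z|^{r+\sigma}).
\]
Hence
\[
\Pi\,d(g_\xi)_w=\epsilon^{-n}\int e^{i\xi\cdot z}\chi(z/\epsilon)\,\Pi\big(F(z)-\Theta(z,0)\big)\,dz+O(\epsilon^{r+\sigma}).
\]

Choose a unit vector $e\in V(w)$ with $|\xi(e)|=\norm{\xi|_{V(w)}}$. Pass to affine coordinates on the plaque, which is a uniformly smooth change of variables, and integrate first along the lines in the direction $e$. Since $\epsilon e^{Lt}\to0$, the derivative of the phase along these lines has modulus at least $C^{-1}e^{-Lt}|\xi|$ on the support of the integrand. Its higher derivatives are $O(|\xi|)$. By Proposition \ref{prop:fast}, applied to a compact neighborhood of $W_0$, the $m$-th derivative of the amplitude along these lines is $O(e^{Lt}\epsilon^{-m})$. So $m$ integrations by parts bound the first term by
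\[
C_me^{Lt}\left(\frac{e^{Lt}}{\epsilon|\xi|}\right)^m=O\big(\tau^{(m-1)\theta/2}\big).
\]
Taking $m$ large proves the claim.

\medskip
\noindent\textbf{Step 2:} \emph{For all $a$, we have $g_\xi(a)=O(e^{Lt}\epsilon^{r+\sigma})$.}

Let $v$ be a point of the plaque $z=0$, and let $g$ be the real or imaginary part of $g_\xi$. Let $\bar g$ be the Taylor polynomial of $g$ of degree $k$ at $v$, in affine coordinates. Apply Lemma \ref{lem:quant} to $\xi$ and $\bar g$. For small $\tau$ the resulting point $w$ lies on the plaque, and it satisfies the hypothesis of Step 1. Also $dg_w-d\bar g_w=O(e^{-ckt})$. Therefore
\[
\norm{dg_v}=\norm{d\bar g_v}\le Ce^{Lt}\norm{\Pi\,d\bar g_w}\le Ce^{Lt}\big(\epsilon^{r+\sigma}+e^{-ckt}\big)\le Ce^{Lt}\epsilon^{r+\sigma}.
\]
Since $g_\xi(0)=0$, the claim follows by integration.

\medskip
\noindent\textbf{Step 3:} \emph{The proof of \eqref{eq:goal}.}

By \eqref{eq:rho},
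\[
h(a,y_0+y)=T(a,y)+\partial_zT(a,0)\rho(a,y)+O(|y|^{r+1}).
\]
Integrate against $\psi_\tau(y)$. Because $\epsilon/\tau=\tau^{-\theta}$ and $\psi$ is a Schwartz function, inserting or removing the factor $\chi(y/\epsilon)$ costs less than any power of $\tau$. The polynomial $T(a,\cdot)$ contributes nothing, and the error term contributes $O(\tau^{r+1})$. Finally, by Fourier inversion and Step 2,
\begin{align*}
\int\psi_\tau(y)\chi(y/\epsilon)\rho(a,y)\,dy&=\frac{\epsilon^n}{(2\pi)^n}\int\widehat\psi(\tau\xi)g_\xi(a)\,d\xi\\
&=O\big(\tau^{-n\theta-\theta/2+(1-\theta)(r+\sigma)}\big).
\end{align*}
By the choice of $\theta$, the exponent is at least $r+\sigma/2$. This proves \eqref{eq:goal} and the theorem.\qed

\subsection{Degenerate pairs and hulls}\label{sec:pairs}
We now relate degenerate pairs to Section \ref{sec:boundary}. Let $\Tc=(E^u)^*\otimes\Bil$, and let $\mathcal K\subset\Tc|_W$ be the kernel of the natural map to $V^*\otimes(\Bil/\Bc)$. The lifts of $W$ to $\wt X$ correspond to a single $\Gamma$-orbit $Z\subset\partial^-$. So $\mathcal K$ is a $\Gamma$-invariant family of subspaces $\mathcal K_x$, for $x\in Z$.

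For $x\in\partial^-$, let $\Lc_x$ be the set of values at $x$ of the continuous local sections of $\Tc$ that lie in $\mathcal K$ at every point of $Z$ in their domain. The dimension of $\Lc_x$ is lower semicontinuous, so it is constant by Observation \ref{obs:min}. Hence $\Lc$ is a $u$-parallel subbundle, and $\Lc(p)\subset\mathcal K(p)$. Stable leaves are charts of $\partial^-$, so $\xi\otimes dg$ is a section of $\Lc$ for every degenerate pair $(\xi,g)$.

Given a hull $(\Psf,\Gsf)$ and $w\in X$, let $I_w$ be the set of isomorphisms $E^s(w)\to E^s(p)$ that take $\Psf_w$ to $\Psf_p$. These act on all tensors.

\begin{lemma}\label{lem:dichotomy}
Let $(\xi,g)$ be a degenerate pair along $W^s(v)$. Suppose either that $\Psf$ is a $u$-parallel hull, or that $\Psf$ is a parallel hull and $\xi\otimes dg$ takes values in a parallel subbundle of $\Lc$. Then each $w\in W^s(v)$ satisfies at least one of the following:
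\begin{enumerate}
\item[(a)] $\iota\,\xi_w$ vanishes on $V(p)$ for all $\iota\in I_w$,
\item[(b)] $\iota\,dg_w\in\Bc(p)$ for all $\iota\in I_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:hull}, we have $\iota(\xi_w\otimes dg_w)\in\mathcal K(p)$ for all $\iota\in I_w$. That is,
\[
(\iota\,\xi_w)|_{V(p)}\otimes\Pi(\iota\,dg_w)=0.
\]
Both factors are real analytic on the connected manifold $I_w\cong\Gsf$, so one of them vanishes identically.
\end{proof}

\section{Optimal regularity}\label{sec:optimal}

In this section we prove the following theorem and deduce Theorem \ref{thm:main}.

\begin{theorem}\label{thm:bunched}
If $\Es>1$ and $(R_\alpha)$ holds for some $\alpha>\Es$, then $E^s$ is $C^\infty$.
\end{theorem}

We assume $\Es>1$ throughout the section. By Theorem \ref{thm:lower} and \eqref{eq:rates}, there is $\beta\in(0,1)$ such that
\begin{equation}\label{eq:bunch}
\norm{A_t(v)}\norm{A_t(v)^{-1}}^{1+\beta}\to0\quad\text{uniformly as }t\to+\infty.
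\end{equation}

\subsection{Parallel subbundles}
The key step is the following proposition.

\begin{proposition}\label{prop:parallel}
Let $\Lc$ be a $u$-parallel subbundle of a tensor bundle $\Tc$. Then there is a parallel subbundle $\Lc^s\subset\Lc$ that contains the values of every polynomial section of $\Lc$ along a stable leaf.
\end{proposition}

We first adapt the usual fiber bunching argument so that it applies to tensors of any order.

\begin{lemma}\label{lem:holder}
Let $\Mc$ be a continuous flow-invariant subbundle of $\Tc$ over a non-empty open invariant set $X_0$. Suppose $\Mc$ is $\beta$-H\"older along stable leaves, locally uniformly on $X_0$. If $v$ has dense forward orbit, then $\Mc$ is defined and $s$-parallel along all of $W^s(v)$. The same holds for unstable leaves and backward orbits.
\end{lemma}

\begin{proof}
In a frame of $E^s$, the subspace $\Mc(v)$ becomes a point of a Grassmannian. Let $\Oc$ be the $\GL_n(\Rb)$-orbit of this point. Since the orbit of $v$ is dense, every fiber of $\Mc$ is represented in $\overline\Oc$. Now $\Oc$ is an embedded submanifold and is open in its closure. So there is a neighborhood $U$ of $v$ with the following property. If $w,w'\in U$ lie on the same stable plaque, then in an $s$-parallel trivialization
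\[
\Mc(w')=J\Mc(w)\quad\text{for some }J\in\GL(E^s(w))\text{ with }\norm{J-1}\le Cd(w,w')^\beta.
\]

Let $v'\in W^s(v)$. There are arbitrarily large $t$ for which this applies to $\varphi_tv$ and $\varphi_tv'$. Put $B=D\varphi_t|E^s(v)$. In affine coordinates we see that $d(\varphi_tv,\varphi_tv')\le C\norm B$. Hence $\Mc(v')=B^{-1}JB\,\Mc(v)$, where
\[
\norm{B^{-1}JB-1}\le C\norm{B^{-1}}\norm B^{1+\beta}.
\]
By duality and \eqref{eq:bunch}, the right side tends to zero. So $\Mc(v')=\Mc(v)$. The unstable case follows by reversing time.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:parallel}]
Let $\Pc_k(v)$ be the space of polynomial sections of $\Tc$ along $W^s(v)$ that have degree at most $k$ and take values in $\Lc$. Its dimension is upper semicontinuous in $v$ and constant on weak stable leaves. So the dimension is constant, and $\Pc_k$ is a continuous vector bundle. Let $\Lc^s=\Pc_0$. This is an $s$-parallel subbundle of $\Lc$.

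\medskip
\noindent\textbf{Step 1:} \emph{Every element of $\Pc_k$ takes values in $\Lc^s$.}

Let $\Mc(v)=\{f(v):f\in\Pc_k(v)\}$, and let $X_0$ be the open invariant set where its dimension is maximal. On $X_0$, the bundle $\Mc$ is continuous and is locally uniformly Lipschitz along stable leaves. Let $v$ have dense forward orbit. By Lemma \ref{lem:holder}, $\Mc$ is constant along $W^s(v)$, so it lies in $\Lc^s$ there. Thus $\Pc_k(v)$ is exactly the space of polynomials of degree at most $k$ with values in $\Lc^s(v)$. At any other point $\Pc_k$ contains the corresponding space, and the dimensions agree.

\medskip
\noindent\textbf{Step 2:} \emph{Consider a uniformly smooth family of sections $f$ of $\Tc$, each defined on a stable ball of fixed radius about some point $v$. If $\dist(f,\Lc)\le\epsilon$ on the ball, then $\dist(f(v),\Lc^s(v))\le C\epsilon^\beta$.}

Fix $k$. For each $v$ there is $R$ such that a polynomial section of degree at most $k$ that lies in $\Lc$ on $W^s_R(v)$ belongs to $\Pc_k(v)$. By upper semicontinuity of dimension and compactness, one $R$ works for all $v$. The supremum of $\dist(\bar f,\Lc)$ over $W^s_R(v)$ is then a continuous seminorm on such sections $\bar f$, with kernel $\Pc_k(v)$. By Step 1 and compactness, a fixed multiple of it bounds $\dist(\bar f(v),\Lc^s(v))$. Applying this at $\varphi_{-t}v$ gives
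\[
\dist(\bar f(v),\Lc^s(v))\le C_ke^{L't}\sup\big\{\dist(\bar f(w),\Lc(w)):w\in W^s_{C_ke^{-ct}}(v)\big\},
\]
where $L'$ depends on $\Tc$ but not on $k$.

Now let $\bar f$ be the Taylor polynomial of $f$ at $v$. For large $t$ we obtain
\[
\dist(f(v),\Lc^s(v))\le C_ke^{L't}(\epsilon+e^{-ckt}).
\]
We may assume that $\epsilon$ is small. The claim follows on choosing $k$ with $ck(1-\beta)\ge L'$ and $t$ with $e^{L't}=\epsilon^{\beta-1}$.

\medskip
\noindent\textbf{Step 3:} \emph{The bundle $\Lc^s$ is $u$-parallel.}

In a box, trivialize $E^s$ by projecting to the $a$-coordinate. This gives a $C^1$ trivialization of $\Tc$ that is uniformly smooth along stable plaques. Let $v,v'$ lie on one unstable plaque at distance $\epsilon$. Extend a unit vector of $\Lc^s(v')$ to an $s$-parallel section $f'$ on the stable plaque of $v'$. Let $f$ be the section on the stable plaque of $v$ given by the same function of $a$.

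For $w$ on the stable plaque of $v$, let $w'$ be the point where the unstable plaque of $w$ meets the stable plaque of $v'$. The foliations are $C^1$, so $d(w,w')\le C\epsilon$, and hence $|f(w)-f'(w')|\le C\epsilon$. Since $\Lc$ is $u$-parallel, it is Lipschitz along unstable plaques. As $f'(w')\in\Lc(w')$, we get $\dist(f(w),\Lc(w))\le C\epsilon$.

Step 2 now gives $\dist(f'(v'),\Lc^s(v))\le C\epsilon^\beta$. So $\Lc^s$ is uniformly $\beta$-H\"older along unstable leaves. By Lemma \ref{lem:holder} it is $u$-parallel along a dense set of leaves, and by continuity along all of them.
\end{proof}

\subsection{The proof of Theorem \ref{thm:bunched}}
Pass to a finite cover with a parallel hull $(\Psf,\Gsf)$, and let $\mathfrak g$ be the Lie algebra of $\Gsf$. A $\Gsf$-invariant subspace of $\Rb^n$ defines a parallel subbundle of $E^s$. This is an invariant distribution on $\partial^-$ which is constant in affine coordinates, hence integrable. By Lemma \ref{lem:foliation}, $\Gsf$ acts irreducibly on $\Rb^n$.

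\medskip
\noindent\textbf{Case 1:} \emph{$\mathfrak g$ contains a matrix $u_0\otimes\nu$ of rank one.}

Choose $p$ with $2\kappa(p)<\alpha$. By Theorem \ref{thm:suff}, it suffices to rule out a degenerate pair $(\xi,g)$ for $\Bc_1$. For such a pair, $\xi\otimes dg$ is a polynomial section of the bundle $\Lc$ of Section \ref{sec:pairs}. By Proposition \ref{prop:parallel}, Lemma \ref{lem:dichotomy} applies. Choose $w$ with $dg_w\ne0$. Alternative (a) is impossible, by irreducibility. So in a frame of $\Psf$, the form $dg_w$ is a non-zero symmetric form $Q$, and there is $\ell\ne0$ with $Q(J\ell,J\ell)=0$ for all $J\in\Gsf$.

Differentiating in the direction $u_0\otimes\nu$ gives $\nu(J\ell)\,Q(J\ell,u_0)=0$. Both factors are analytic on $\Gsf$, and $\Gsf\ell$ spans $\Rb^n$. Hence $Q(\cdot,u_0)=0$. The same argument applies to the conjugates of $u_0\otimes\nu$, so $Q(\cdot,Ju_0)=0$ for all $J\in\Gsf$. By irreducibility $Q=0$, which is a contradiction.

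\medskip
\noindent\textbf{Case 2:} \emph{$\mathfrak g$ contains no matrix of rank one.}

Let $\Phi$ be the stable holonomy between two unstable plaques of a box. Use affine coordinates on both plaques that are dual to frames of $\Psf$. Since $\Psf$ is parallel, $D\Phi$ takes values in the transposed group $\Gsf^T$. Locally write $\Gsf^T=\{\Psi=0\}$ for a smooth submersion $\Psi$, so that $\Psi(D\Phi)=0$. No tangent space of $\Gsf^T$ contains a matrix of rank one.

The difference quotients $u$ of $\Phi$ therefore solve linear systems $M\,Du=0$, where $M$ is bounded in $C^{r_0-1}$ and is bounded below on matrices of rank one. So they solve the systems $\operatorname{div}(M^TM\,Du)=0$, which satisfy the Legendre--Hadamard condition. The interior Schauder estimates \cite[Chapter 5]{GM} show that $\Phi$ is $C^{r_0+1}$, and then inductively that it is $C^\infty$. The bounds are uniform over the plaques.

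Thus the projection of the box along stable plaques to a fixed unstable plaque is uniformly smooth along unstable plaques. It is constant along stable plaques. By Journ\'e's theorem \cite{Jou}, a function that is uniformly smooth along two complementary continuous foliations with uniformly smooth leaves is smooth. So this projection is a smooth submersion, and $E^s$ is $C^\infty$.\qed

\subsection{The proof of Theorem \ref{thm:main}}
By Theorem \ref{thm:lower}, the bundle $E^s$ and the graph $\Lambda_o$ are $C^\alpha$ for all $\alpha<\Es(N)$. Suppose some non-empty open $U\subset\Lambda_o$ is a $C^\alpha$-submanifold with $\alpha>\Es(N)$. Since $\Lambda_o$ is the graph of a $C^1$ map, $E^s$ is then $C^\alpha$ on a disc in $T^1_o\wt N$. This disc is transverse to the weak stable foliation.

By Theorem \ref{thm:butler}, $\Es(N)<2$. Decrease $\alpha$ so that $\Es(N)<\alpha<\min\{2,2\Es(N)-1\}$, and choose $r_0<\Es(N)$ with $\alpha<2r_0-1$. Then $(R_\alpha)$ holds, so $N$ is locally symmetric by Theorems \ref{thm:bunched} and \ref{thm:BFL}. But a locally symmetric $N$ of non-constant curvature has $\Es(N)=1$. This contradiction proves the second formula, and the first follows from it.\qed

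\section{Necessary conditions for differentiability}\label{sec:nec}

We now drop the assumption $\Es>1$. Recall that $E^s$ and $E^u$ are $C^{r_0}$, with $1<r_0<2$.

\begin{theorem}\label{thm:nec}
Let $p$ be a periodic point. Then $E^s$ is $C^\infty$ in each of the following cases:
\begin{enumerate}
\item $n$ is even and $r_0>2\kappa(p)$,
\item $r_0>\max\{1+\kappa(p),\,2-\kappa(p)\}$.
\end{enumerate}
\end{theorem}

Pass to a finite cover with a $u$-parallel hull $(\Psf,\Gsf)$, and lift $p$. Since $(R_{r_0})$ holds, it suffices by Theorem \ref{thm:suff} to rule out degenerate pairs, for $\Bc_1$ in case (1) and for $\Bc_2$ in case (2).

\subsection{The proof of part (1)}
We use a degree argument from Brin and Gromov's work on frame flows \cite{BG}. Trivialize $\Psf$ over two hemispheres of $\partial^-$, and let $J:S^{n-1}\to\Gsf$ be the transition map. For any $\ell\ne0$, the degree of $x\mapsto J(x)\ell/|J(x)\ell|$ is, up to sign, the Euler characteristic of $S^n$. This equals $2$, so the map is onto. Thus $\Gsf$ is transitive on the rays of $\Rb^n$.

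Let $(\xi,g)$ be a degenerate pair for $\Bc_1$, and apply Lemma \ref{lem:dichotomy} at a point $w$ where $dg_w\ne0$. Alternative (a) gives $\xi=0$. Alternative (b) says that $dg_w$ is symmetric and that $dg_w(\ell,\ell)=0$ for all $\ell$. Both are impossible.\qed

\subsection{The proof of part (2)}
We need one lemma for each alternative in Lemma \ref{lem:dichotomy}.

\begin{lemma}\label{lem:span}
Suppose $r_0>2-\kappa(p)$. Then for every $v$, the $s$-parallel transports of the spaces $V(w)$, for $w\in W^s(v)\cap W$, span $E^u(v)$.
\end{lemma}

\begin{proof}
Each unstable leaf in a lift of $W$ is a chart of $\partial^+$. In this chart the translations by vectors of $V$ are local $C^1$ flows. Let $D_y\subset T_y\partial^+$ be the span of the generators of all these flows at $y$. We must show that $D_y=T_y\partial^+$. By Observation \ref{obs:min}, $D$ has constant rank $k>0$. The charts are $C^{r_0}$-compatible, so $D$ is locally $(r_0-1)$-H\"older.

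In the chart $W^u(p)=E^u(p)$, the return map is a linear map $A$, and $D(Az)=AD(z)$. So for $e\in V(p)$ and $m\ge0$,
\[
\dist\big(D(z+e),D(z)\big)\le C\norm{A^m}\norm{A^{-m}}\,|A^{-m}e|^{r_0-1}.
\]
Since $\lambda_1/\lambda_n<\lambda_1^{r_0-1}$, the right side tends to zero. So all our flows preserve $D$.

Near a given point, choose $k$ of these flows $\phi^1,\dots,\phi^k$ whose generators span $D$, and a $C^1$ disc $\Sigma$ transverse to $D$ of dimension $n-k$. The map
\[
(t_1,\dots,t_k,z)\mapsto\phi^1_{t_1}\circ\dots\circ\phi^k_{t_k}(z),\qquad z\in\Sigma,
\]
is a local $C^1$ diffeomorphism whose derivatives in $t_1,\dots,t_k$ span $D$. So $D$ is integrable, and $k=n$ by Lemma \ref{lem:foliation}.
\end{proof}

The next proof follows the matching functions technique of Gogolev and Rodriguez Hertz \cite{GRH}.

\begin{lemma}\label{lem:match}
Let $f$ be a $C^1$ function on an open subset $U$ of a stable leaf. If $df_w$ vanishes on $H(w)$ for every $w\in U\cap W$, then $df=0$.
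\end{lemma}

\begin{proof}
Regard $H$ as a family of subspaces $H_x\subset T_x\partial^-$, for $x\in Z$. Consider all local $C^1$ functions on $\partial^-$ whose differentials vanish on these subspaces. By Observation \ref{obs:min}, their differentials span a subbundle of $T^*\partial^-$ of constant rank $k$. Locally $k$ of the differentials span it, so its annihilator is a $\Gamma$-invariant integrable distribution. This distribution contains $H_x\ne0$ for $x\in Z$. By Lemma \ref{lem:foliation}, $k=0$.
\end{proof}

Now let $(\xi,g)$ be a degenerate pair for $\Bc_2$ along $W^s(v)$. The alternatives (a) and (b) of Lemma \ref{lem:dichotomy} define two closed sets that cover the leaf. For $w\in W$, the flow and $u$-parallel transport give an element of $I_w$ that preserves $V$ and $H$. So at such a point, (a) implies $\xi|_{V(w)}=0$ and (b) implies $dg_w|_{H(w)}=0$.

If (b) held on a non-empty open set, the polynomial $g$ would be constant by Lemma \ref{lem:match}. So (a) holds on a dense set, and hence everywhere. Then $\xi=0$ by Lemma \ref{lem:span}, which is a contradiction.\qed

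\subsection{The proofs of Theorems \ref{thm:odd} and \ref{thm:gap}}

\begin{proof}[Proof of Theorem \ref{thm:odd}]
Theorem \ref{thm:lower} shows that ($\dagger$) implies ($\ddagger$). Suppose $E^s$ is $C^{r_0}$ with $1<r_0<2$, but $\Es(N)\le1$. Then $2\kappa(p)<r_0$ for some $p$. By Theorems \ref{thm:nec}(1) and \ref{thm:BFL}, $N$ is locally symmetric. Its dimension is odd, so its curvature is constant and $\Es(N)=2$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Periodic points with $\kappa(p)<1$ exist by Theorem \ref{thm:butler}. For such a point, $\max\{1+\kappa(p),2-\kappa(p)\}<2$. If $\alpha(N)$ exceeded this number, then $E^s$ would be $C^\infty$ by Theorem \ref{thm:nec}(2), and $N$ would be locally symmetric by Theorem \ref{thm:BFL}.
\end{proof}

\begin{thebibliography}{Has94b}

\bibitem[BFL92]{BFL} Y. Benoist, P. Foulon and F. Labourie, \emph{Flots d'Anosov \`a distributions stable et instable diff\'erentiables}, J. Amer. Math. Soc. 5 (1992), 33--74.

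\bibitem[BCG95]{BCG} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995), 731--799.

\bibitem[BG80]{BG} M. Brin and M. Gromov, \emph{On the ergodicity of frame flows}, Invent. Math. 60 (1980), 1--7.

\bibitem[But18]{But} C. Butler, \emph{Rigidity of equality of Lyapunov exponents for geodesic flows}, J. Differential Geom. 109 (2018), 39--79.

\bibitem[FK90]{FK} R. Feres and A. Katok, \emph{Anosov flows with smooth foliations and rigidity of geodesic flows on three-dimensional manifolds of negative curvature}, Ergodic Theory Dynam. Systems 10 (1990), 657--670.

\bibitem[Fou94]{Fou} P. Foulon, \emph{Feuilletages des sph\`eres et dynamiques Nord-Sud}, C. R. Acad. Sci. Paris S\'er. I Math. 318 (1994), 1041--1042.

\bibitem[Ghy87]{Ghy} \'E. Ghys, \emph{Flots d'Anosov dont les feuilletages stables sont diff\'erentiables}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987), 251--270.

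\bibitem[GM12]{GM} M. Giaquinta and L. Martinazzi, \emph{An introduction to the regularity theory for elliptic systems, harmonic maps and minimal graphs}, second edition, Edizioni della Normale, 2012.

\bibitem[GRH22]{GRH} A. Gogolev and F. Rodriguez Hertz, \emph{Smooth rigidity for higher dimensional contact Anosov flows}, arXiv:2206.06449.

\bibitem[Gui05]{Gui} O. Guichard, \emph{Sur la r\'egularit\'e H\"older des convexes divisibles}, Ergodic Theory Dynam. Systems 25 (2005), 1857--1880.

\bibitem[Ham95]{Ham} U. Hamenst\"adt, \emph{Invariant two-forms for geodesic flows}, Math. Ann. 301 (1995), 677--698.

\bibitem[Has92]{Has92} B. Hasselblatt, \emph{Bootstrapping regularity of the Anosov splitting}, Proc. Amer. Math. Soc. 115 (1992), 817--819.

\bibitem[Has94a]{Has94a} B. Hasselblatt, \emph{Regularity of the Anosov splitting and of horospheric foliations}, Ergodic Theory Dynam. Systems 14 (1994), 645--666.

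\bibitem[Has94b]{Has94b} B. Hasselblatt, \emph{Periodic bunching and invariant foliations}, Math. Res. Lett. 1 (1994), 597--600.

\bibitem[HP75]{HP} M. Hirsch and C. Pugh, \emph{Smoothness of horocycle foliations}, J. Differential Geom. 10 (1975), 225--238.

\bibitem[HPS77]{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[HK90]{HK} S. Hurder and A. Katok, \emph{Differentiability, rigidity and Godbillon-Vey classes for Anosov flows}, Publ. Math. Inst. Hautes \'Etudes Sci. 72 (1990), 5--61.

\bibitem[Jou88]{Jou} J.-L. Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana 4 (1988), 187--193.

\bibitem[Kal11]{Kal} B. Kalinin, \emph{Liv\v sic theorem for matrix cocycles}, Ann. of Math. 173 (2011), 1025--1042.

\bibitem[Kan88]{Kan} M. Kanai, \emph{Geodesic flows of negatively curved manifolds with smooth stable and unstable foliations}, Ergodic Theory Dynam. Systems 8 (1988), 215--239.

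\bibitem[Ope26]{OAI} OpenAI, \emph{Entropy equality and local symmetry in negative curvature}, preprint, 2026, github.com/openai/math.

\bibitem[Sch98]{Sch} S. Schreiber, \emph{On growth rates of subadditive functions for semiflows}, J. Differential Equations 148 (1998), 334--350.

\bibitem[ZZ19]{ZZ} T. Zhang and A. Zimmer, \emph{Regularity of limit sets of Anosov representations}, arXiv:1903.11021.

\bibitem[Zim84]{Zim} R. J. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
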